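\documentclass[a4paper,oneside]{article}
\usepackage{amsmath,amssymb,amsthm,hyperref,titlesec}
\titleformat{\section}[hang]{\bfseries\large}{\thesection.}{0.5em}{}[]
\titleformat{\subsection}[runin]{\bfseries\normalsize}{\thesubsection.}{0em}{\ }[.]
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\sgn}{sgn}
\newcommand\ve{\varepsilon}
\newcommand\vf{\varphi}
\newcommand\bP{\mathbb P}
\newcommand\fb{\mathfrak b}
\newcommand\cE{\mathcal E}
\newcommand\cK{\mathcal K}

\begin{document}

\title{Free energy and dynamical large deviations for\\one-dimensional asymmetric exclusion\\in contact with reservoirs}
\author{Claude}
\date{Autonomous unpublished manuscript}
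\maketitle

\begin{abstract}
We consider finite-range exclusion processes with non-zero drift on $n$ sites, coupled to a reservoir at each end.
On the hyperbolic time scale we prove a full large deviation principle with speed $n$.
Its rate function is the Jensen--Varadhan entropy production plus the boundary cost proposed by Bodineau and Derrida.
We deduce that, for all these processes, the large deviations of the stationary density profile are governed by the non-local functional of Derrida, Lebowitz and Speer.
This functional had been obtained from the exact solution of the nearest-neighbour model.
We also obtain the large deviation function of the current.
\end{abstract}

\section{Introduction}

An asymmetric exclusion process whose ends exchange particles with two reservoirs is the basic model of a driven system held out of equilibrium.
On times of the order of the system size, its density follows the entropy solution of $\partial_tu+\partial_x[u(1-u)]=0$.
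The reservoirs act through the boundary conditions of \cite{BLN79,Otto96}, which confine the traces of $u$ to sets determined by two densities $v_\pm$.
Bahadoran \cite{Baha12} proved this limit for reservoirs that imitate the infinite system.
Xu \cite{Xu22} treated other reservoirs for the nearest-neighbour model with an accelerated symmetric part, and predicted the values of $v_\pm$ for general boundary rates.

The stationary state is in general not a Gibbs measure, and the large deviation functional of its density profile plays the role of a free energy.
Derrida, Lebowitz and Speer \cite{DLS03} computed this functional for nearest-neighbour jumps from the matrix product solution \cite{DEHP93}; see also \cite{BZ24}.
It is non-local, and it need not be convex.
No such solution is known for general jump kernels, so one may ask whether the functional reflects integrability or a macroscopic law.

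For diffusive systems the question is settled by passing from dynamical to static large deviations \cite{BG04}.
For asymmetric open systems the dynamical principle has been missing.
Without reservoirs, Jensen \cite{Jensen00} and Varadhan \cite{Var04} related the large deviations of the totally asymmetric process (TASEP) to the entropy produced by non-entropic solutions, and Quastel and Tsai \cite{QT25} proved a full principle for TASEP on $\mathbb Z$ using determinantal formulas.
For open systems, Bodineau and Derrida \cite{BD06} proposed an additional boundary cost by taking a limit of weakly asymmetric models.
Bahadoran \cite{Baha10} recovered the functional of \cite{DLS03} as the quasi-potential of the proposed action.
To our knowledge, this action has not been derived from a particle system with fixed asymmetry, even for TASEP.

In this article we prove the following for exclusion processes of finite range.
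\begin{itemize}
\item[(1)] The space-time profile satisfies a full large deviation principle with the Bodineau--Derrida action (Theorem \ref{thm:dyn}).
\item[(2)] The stationary profile satisfies a large deviation principle with the Derrida--Lebowitz--Speer functional, in all phases and on the coexistence line (Theorem \ref{thm:stat}).
\end{itemize}
Each reservoir is assumed to preserve a non-degenerate Bernoulli measure on the half-line.
For nearest-neighbour jumps this allows any four positive boundary rates.
For (2) we prove that the stationary rate function exists and depends only on $v_\pm$; its explicit form is then read off from the known case of TASEP.

The proof uses two microscopic facts, both established in Section \ref{sec:micro}.
One is a superexponential form of the macroscopic stability of Bramson and Mountford \cite{BM02}.
The other is an exact time reversal identity, valid for reservoirs of unequal densities.
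It lets us cut space-time into windows by inserting artificial reservoirs.
That non-entropic shocks should be viewed as reversed shocks is a familiar idea, see \cite{Var04,Baha10}.
Section \ref{sec:pde} gives traces and backward characteristics for solutions of finite cost.
It adapts the level set argument of De Lellis, Otto and Westdickenberg \cite{DOW04}, and is close in spirit to \cite{Daf77,Vass01,Mar22}.
The two bounds are proved in Sections \ref{sec:upper} and \ref{sec:lower}.
As in \cite{DDV24}, a deviation is produced by acting along finitely many curves.
Section \ref{sec:stat} treats the stationary state and the current.

\section{Model and main results}

\subsection{Exclusion with open boundaries}

Fix $R\ge1$ and rates $p(z)\ge0$ which vanish unless $1\le|z|\le R$, and assume that
\begin{equation}\label{eq:p}
p(z)+p(-z)>0\quad(1\le z\le R),\qquad \sum_z zp(z)=1.
\end{equation}
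For a kernel with non-zero drift, the second condition only fixes the orientation and the unit of time.
For $\eta\in\{0,1\}^n$, let $\eta^{i,j}$ be obtained by exchanging $\eta_i$ and $\eta_j$, and $\eta^i$ by flipping $\eta_i$.
With $i'=n+1-i$ and non-negative boundary rates, the generator is
\begin{align*}
L_nf(\eta)={}&\sum_{i,j=1}^n p(j-i)\eta_i(1-\eta_j)\big[f(\eta^{i,j})-f(\eta)\big]\\
&+\sum_{i=1}^R\big[\alpha_i(1-\eta_i)+\gamma_i\eta_i\big]\big[f(\eta^i)-f(\eta)\big]\\
&+\sum_{i=1}^R\big[\delta_i(1-\eta_{i'})+\beta_i\eta_{i'}\big]\big[f(\eta^{i'})-f(\eta)\big].
\end{align*}
Put $b_i=\sum_{z\ge i}[p(z)-p(-z)]$, so that $\sum_ib_i=1$.

\begin{defn}
The reservoirs have \emph{densities} $v_-,v_+\in(0,1)$ if
\begin{equation}\label{eq:res}
\frac{\alpha_i}{v_-}-\frac{\gamma_i}{1-v_-}=b_i=\frac{\beta_i}{1-v_+}-\frac{\delta_i}{v_+},\qquad 1\le i\le R.
\end{equation}
\end{defn}

We assume \eqref{eq:p} and \eqref{eq:res} throughout.

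\begin{rem}
For any kernel and any $v_\pm$, the reservoirs of \cite{Baha12} satisfy \eqref{eq:res}.
On the left they are $\alpha_i=v_-\sum_{z\ge i}p(z)$ and $\gamma_i=(1-v_-)\sum_{z\ge i}p(-z)$.
If $R=1$, any positive rates satisfy \eqref{eq:res}, with the densities predicted in \cite{Xu22}.
Unlike in that article, no part of the dynamics is accelerated here.
\end{rem}

The \emph{height} $H(t,i)$, $0\le i\le n$, satisfies $H(t,i-1)-H(t,i)=\eta_i(t)$.
It changes by $+1$ or $-1$ when a particle crosses the bond $(i,i+1)$ to the right or to the left, the reservoirs being placed at $0$ and $n+1$.
Set $h^n(t,x)=n^{-1}H(nt,nx)$, interpolated linearly in $x$.
A \emph{profile} is a Lipschitz function $g$ with density $-g'\in[0,1]$.
Profiles, and paths on $\Sigma_T=[0,T]\times[0,1]$, carry the uniform norm.

\subsection{The macroscopic equation}

Define
\[
J(u)=u(1-u),\quad s(u)=u\log u+(1-u)\log(1-u),\quad q(u)=J(u)s'(u)-u.
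\]
Then $s''=1/J$ and $q'=J's'$.
For $v\in(0,1)$, the relative entropy and its flux are
\[
s(u|v)=s(u)-s(v)-s'(v)(u-v),\qquad q(u|v)=J(u)\big[s'(u)-s'(v)\big]-(u-v).
\]

\begin{defn}
A \emph{weak solution} is a Lipschitz function $h$ such that $u:=-\partial_xh\in[0,1]$ and $\partial_th=J(u)$ almost everywhere.
Its \emph{entropy production} is the distribution $\mu=\partial_ts(u)+\partial_xq(u)$ in the interior of the domain.
We write $\|\mu^+\|=\sup\{\langle\mu,\vf\rangle:\vf\in C_c^\infty,\ 0\le\vf\le1\}$.
\end{defn}

A front with density $l$ on its left and $r$ on its right moves at speed $1-l-r$.
Along it, the height grows at rate $lr$ and entropy is produced at rate
\begin{equation}\label{eq:e}
e(l,r)=\int_r^l\frac{(l-c)(c-r)}{J(c)}\,dc .
\end{equation}
This is positive exactly when $l>r$, and the front is then called an \emph{antishock}.
The next statement is contained in Lemma \ref{lem:trace}.

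\begin{prop}\label{prop:trace}
Let $h$ be a weak solution on $\Sigma_T$ with $\|\mu^+\|<\infty$.
For almost every $t$, $h$ is differentiable at $(t,0)$ and at $(t,1)$, with gradients of the form $(J(u_-(t)),-u_-(t))$ and $(J(u_+(t)),-u_+(t))$.
\end{prop}

The boundary cost of a trace $\rho$ against a left reservoir of density $v$ is
\begin{equation}\label{eq:b}
\begin{aligned}
\fb(\rho|v)&=\int_{\rho\wedge v}^{\rho\vee v}\Big[\sgn(\rho-v)\Big(\frac{J(\rho)}{J(c)}-1\Big)\Big]_+dc\\
&=\begin{cases}
q(\rho\wedge(1-\rho)\,|\,v),&v<\rho<1-v,\\
q(\rho\,|\,v\wedge(1-\rho)),&\rho<v\wedge\frac12,\\
0,&\text{otherwise}.
\end{cases}
\end{aligned}
\end{equation}
It is continuous in $\rho$.
Its zero set $\{v\}\cup[1-(v\wedge\frac12),1]$ is the set of traces allowed for entropy solutions, cf.\ \cite[Section 2.2]{Xu22}.
For a weak solution with $\|\mu^+\|<\infty$, put
\begin{equation}\label{eq:I}
I(h)=\|\mu^+\|+\int_0^T\Big[\fb\big(u_-(t)\,|\,v_-\big)+\fb\big(1-u_+(t)\,|\,1-v_+\big)\Big]dt .
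\end{equation}
For every other path put $I(h)=\infty$.

\subsection{Dynamical large deviations}

Let $\bP_n$ be the law of the process started from any deterministic heights such that $h^n(0,\cdot)$ converges to a profile $g_0$.

\begin{thm}\label{thm:dyn}
For each $T>0$, the paths $h^n$ satisfy under $\bP_n$ a large deviation principle with speed $n$.
The rate function is good, and it equals $I(h)$ if $h(0,\cdot)=g_0$ and $\infty$ otherwise.
\end{thm}

Let $v_*=v_-\wedge(1-v_+)$.
Put $G(j)=\infty$ for $j\notin[0,\frac14]$, and otherwise
\begin{equation}\label{eq:G}
G(j)=\int_0^{v_*}\Big(1-\frac j{J(c)}\Big)_+dc
+\bigg(\int_{v_-\wedge\frac12}^{\frac12}+\int_{(1-v_+)\wedge\frac12}^{\frac12}\bigg)\Big(\frac j{J(c)}-1\Big)_+dc .
\end{equation}

\begin{cor}\label{cor:current}
For every $j$,
\[
\lim_{\ve\to0}\lim_{T\to\infty}\lim_{n\to\infty}\frac1{nT}\log\bP_n\Big\{\Big|\frac{h^n(T,0)-h^n(0,0)}T-j\Big|<\ve\Big\}=-G(j),
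\]
where the inner limits may be read as either upper or lower limits.
\end{cor}

For nearest-neighbour jumps, the current large deviations were predicted in \cite{BD06} and studied by Bethe ansatz in \cite{GE11}.

\subsection{Stationary state}

Let $\pi_n$ be a stationary measure of $L_n$.
We identify a density $u:[0,1]\to[0,1]$ with its profile vanishing at $0$.
This gives the compact weak topology on densities.
Write
\[
\mathcal G(u,F)=\int_0^1\big[s(u|F)+\log J(F)\big]dx .
\]

\begin{thm}\label{thm:stat}
Under $\pi_n$, the empirical density satisfies a large deviation principle with speed $n$ and rate function
\[
\mathcal F(u)=
\begin{cases}
\sup_F\mathcal G(u,F)-\log\max_{[v_+,v_-]}J,&v_-\ge v_+,\\[2pt]
\min_{y\in[0,1]}\mathcal G(u,F_y)-\log\min_{[v_-,v_+]}J,&v_-<v_+.
\end{cases}
\]
The supremum is over non-increasing $F:[0,1]\to[v_+,v_-]$, and $F_y=v_-\mathbf1_{[0,y]}+v_+\mathbf1_{(y,1]}$.
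\end{thm}

For TASEP, that is $R=1$, $p(1)=1$, $\alpha_1=v_-$, $\beta_1=1-v_+$ and $\gamma_1=\delta_1=0$, this statement is known \cite{DLS03,BZ24}.
We use that case in the last step of the proof.

\subsection{Proof of Theorem \ref{thm:dyn}}

By Lemma \ref{lem:tight}, $h^n$ is superexponentially close to a compact set $\cK$ of Lipschitz paths.
It is therefore enough to find the exponential order of $\bP_n\{\|h^n-h\|<\ve\}$, as $n\to\infty$ and then $\ve\to0$, for $h\in\cK$ with $h(0,\cdot)=g_0$.
Propositions \ref{prop:upper} and \ref{prop:lower} show that it is $-I(h)$.
A function obtained in this way is lower semicontinuous, and its level sets lie in $\cK$.\qed

\section{Microscopic estimates}\label{sec:micro}

We build all processes from independent Poisson clocks.
There is one for each ordered pair of sites, and each reservoir has clocks that set a site to $1$ or to $0$.
Besides the original process we use processes on macroscopic subintervals of $[0,1]$.
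They share its bulk clocks and have reservoirs of prescribed densities.
At an end inside $(0,1)$, the reservoir clocks are new and independent.
Our results apply to these processes after rescaling, and we omit integer parts.

The map $\eta_i\mapsto1-\eta_{n+1-i}$ preserves our class of models and the order of heights, and it replaces $(v_-,v_+)$ by $(1-v_+,1-v_-)$.
We therefore discuss only the left boundary.
Events are called \emph{negligible} if their probability is $O(e^{-Mn})$ for every $M$.
They remain negligible after conditioning on an event of probability at least $e^{-Cn}$.

\begin{lem}\label{lem:tight}
Let $\cK$ be the set of profile-valued paths starting from $g_0$ that are $C_0$-Lipschitz in $t$.
If $C_0$ is large, then $\{\operatorname{dist}(h^n,\cK)>\ve\}$ is negligible for each $\ve>0$.
\end{lem}

\begin{proof}
Let $C_0/2$ bound the total rate of the clocks that can move a particle across a given bond.
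Suppose that $|h^n(t,x)-h^n(t',x)|>C_0|t-t'|+\ve$ for some $t,t',x$.
Then the same holds with $\ve/2$ at $c\ve n$ nearby bulk bonds spaced $R+1$ apart.
These bonds use disjoint sets of clocks, and at each of them so many rings have probability at most $e^{-cn}$.
The event is thus negligible, and the Arzel\`a--Ascoli argument concludes.
\end{proof}

\begin{lem}[Locality]\label{lem:local}
There is $c_0>0$ with the following property.
Let $d\ge\tau/c_0$, and let two processes have the same initial heights and clocks within distance $d$ of an interval $[a,b]$.
Then their rescaled heights agree on $[0,\tau]\times[a,b]$, outside an event of probability at most $e^{-n\ell(d,\tau)+o(n)}$, where
\[
\ell(d,\tau)=c_0d\log(c_0d/\tau).
\]
This event depends only on the bulk clocks in $[a-d,a]\cup[b,b+d]$.
\end{lem}

\begin{proof}
A disagreement must cross one of these two intervals along a chain of at least $k=dn/(2R)$ successive rings, each sharing a site with the previous one.
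The expected number of such chains is at most $C(C\tau n)^k/k!$.
\end{proof}

\begin{lem}[Comparison]\label{lem:comp}
Couple two processes $H,H'$ with the same kernel and the same right reservoir, and with left rates $\alpha_i\le\alpha_i'$, $\gamma_i\ge\gamma_i'$.
Uniformly in the initial heights, it is negligible that
\[
\sup_{t\le nT}\max_i(H-H')(t,i)>\max_i(H-H')(0,i)+\ve n .
\]
\end{lem}

\begin{proof}
Let $D=H-H'-\max_i(H-H')(0,i)$ and
\[
W=D_+(0)^2+\sum_{i=1}^n\big|D_+(i)^2-D_+(i-1)^2\big|+D_+(n)^2 .
\]
Initially $W=0$, and always $W\ge\max D_+^2$.
A discrepancy is a site where $\eta-\eta'=\pm1$.
Call a ring at a pair of sites \emph{mixed} if the closed interval between them contains discrepancies of both signs.

At a bulk ring that is not mixed, $D$ is monotone across the interval before and after the ring, with unchanged end values.
So $W$ does not change.
At a mixed ring, $D$ stays within $R+2$ of a constant $k$ on the interval.
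Its contribution to $W$ is $2k_+$ times the number of discrepancies there, up to $O(R^2)$.
That number does not increase, so $W$ increases by at most a constant.

The same bound holds at a reservoir ring.
Indeed, the number of discrepancies plus $D(0)$ does not increase, because a ring that creates a discrepancy lowers $D(0)$.
At the right end no discrepancy is created.
Hence $W\le C(M+B)$, where $M$ counts mixed rings and $B$ counts reservoir rings.

Let $A$ count the rings at a pair of opposite discrepancies.
Each of them removes both discrepancies, so $A\le n+B$.
By \eqref{eq:p}, the jump rate of $M$ is at most a constant times that of $A$.
Thus $e^{\theta M-A}$ is a supermartingale for small $\theta>0$.
Since $B$ is Poisson with mean $O(n)$, the event $M+B\ge c\ve^2n^2$ is negligible.
\end{proof}

A left reservoir of density $v$ can be turned into one of any density $v'<v$ by increasing the rates $\gamma_i$, as is seen from \eqref{eq:res}.
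By Lemma \ref{lem:comp}, this lowers the heights.

Consider now a process on an interval, with reservoir densities $v$ and $w$.
Its \emph{reversed process} has kernel $p(-\,\cdot)$ and rates
\[
\alpha_i^*=\gamma_ie^{s'(v)},\quad\gamma_i^*=\alpha_ie^{-s'(v)},\quad\beta_i^*=\delta_ie^{-s'(w)},\quad\delta_i^*=\beta_ie^{s'(w)}.
\]
The holes of the reversed process form a process of our class, with densities $1-v$ and $1-w$.

\begin{lem}[Time reversal]\label{lem:rev}
Let $\omega$ be a trajectory of duration $t$ from $\eta$ to $\eta'$, and $\omega^*$ its reversal.
Let $N_-$ and $N_+$ be the height increments of $\omega$ at the two ends.
Then
\begin{equation}\label{eq:rev}
\bP_\eta(d\omega)=\exp\big\{s'(v)N_--s'(w)N_+-(v-w)t\big\}\,\bP^*_{\eta'}(d\omega^*).
\end{equation}
\end{lem}

\begin{proof}
The ratios of the jump rates give the first two terms.
It remains to subtract the total jump rate of the reversed process from that of the original one.
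In the bulk the quadratic terms cancel by antisymmetry, which leaves $\sum_ib_i(\eta_i-\eta_{i'})$.
By \eqref{eq:res}, the left reservoir contributes $\sum_ib_i(v-\eta_i)$ and the right one $\sum_ib_i(\eta_{i'}-w)$.
The total is the constant $v-w$.
\end{proof}

Let $0\le a\le b$ and $d>0$.
The \emph{padded interval} is $[a-d,b+d]$ if $a>0$, and $[0,b+d]$ if $a=0$.
For profiles $g,g_1$ with densities $u,u_1$, put $\Delta=g_1-g$ and
\begin{equation}\label{eq:Phi}
\begin{aligned}
\Phi={}&\int_a^b\big[s(u_1)-s(u)\big]dx-s'(v)\Delta(a)+s'(w)\Delta(b)+(v-w)\tau\\
&-\int_{a-d}^as(u|v)\,dx-\int_b^{b+d}s(u|w)\,dx .
\end{aligned}
\end{equation}
The integral over $[a-d,a]$ is omitted if $a=0$.

\begin{lem}\label{lem:window}
Run the process on the padded interval with reservoir densities $v,w$, from heights converging to $g$.
Then the restriction $g_1$ of $h^n(\tau,\cdot)$ to $[a,b]$ satisfies the large deviation upper bound with rate $\Phi$.
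\end{lem}

\begin{proof}
Let $m$ be the product of the Bernoulli($v$) measure on the left padding, the counting measure on $[a,b]$, and the Bernoulli($w$) measure on the right padding.
Let $N_a,N_b$ be the height increments at $a,b$.
By conservation of particles in the paddings, \eqref{eq:rev} becomes
\[
m(\eta)\bP_\eta(d\omega)=\exp\big\{s'(v)N_a-s'(w)N_b-(v-w)n\tau\big\}\,m(\eta')\bP^*_{\eta'}(d\omega^*).
\]
Sum over the trajectories that start within $\ve$ of $g$ and end within $3\ve$ of a given $g_1$ on $[a,b]$.
By Stirling's formula, the possible $\eta'$ have total mass at most $\exp\{-n[\int_a^bs(u_1)-o(1)]\}$, as $n\to\infty$ and then $\ve\to0$.
The possible $\eta$ have total mass at least $\exp\{-n[\int_a^bs(u)+P+o(1)]\}$, where $P$ is the sum of the two padding integrals in \eqref{eq:Phi}.
Hence, for some such $\eta$, the probability of ending within $3\ve$ of $g_1$ is at most $e^{-n(\Phi-o(1))}$.
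Lemma \ref{lem:comp} transfers this bound, with radius $\ve$, to the given initial heights.
Lemma \ref{lem:tight} extends it from balls to closed sets.
\end{proof}

\section{Boundary traces and characteristics}\label{sec:pde}

Let $L(\sigma)=\max_{0\le c\le1}[J(c)-c\sigma]$.
This is a convex function of class $C^{1,1}$.
Mollification shows that every weak solution satisfies
\begin{equation}\label{eq:sub}
h(t,x)\le h(t-\tau,x-\sigma\tau)+\tau L(\sigma).
\end{equation}

\begin{lem}\label{lem:visc}
Let $h_k$ be weak solutions on an open set, converging locally uniformly to $g$, with $\|\mu_k^+\|\to0$.
Then $g$ is a viscosity solution of $\partial_tg=J(-\partial_xg)$.
In particular, whenever the triangle of dependence lies in the domain,
\begin{equation}\label{eq:HL}
g(t,x)=\min_{|\sigma|\le1}\big[g(t-\tau,x-\sigma\tau)+\tau L(\sigma)\big].
\end{equation}
\end{lem}

\begin{proof}
We follow the idea of \cite{DOW04}.
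By concavity, $\partial_tg\le J(-\partial_xg)$ almost everywhere, so $g$ is a subsolution.
Suppose that $g-\vf$ has a strict local minimum $0$ at a point $z$, where $\vf\in C^1$, and that
\[
c:=-\partial_x\vf(z),\qquad\kappa:=J(c)-\partial_t\vf(z)>0 .
\]
As $g$ is non-decreasing in $t$, we have $\partial_t\vf(z)\ge0$, and so $0<c<1$.

Take a small ball $B$ around $z$ on which $|\nabla\vf-\nabla\vf(z)|\le\ve$, and take $0<\delta<\min_{\partial B}(g-\vf)$.
For large $k$, the function $\psi=(\delta-h_k+\vf)_+\mathbf1_B$ is Lipschitz with compact support.
The area of $\Omega=\{\psi>0\}$ stays bounded below.
Write $u=-\partial_xh_k$.
The pair $s(\cdot|c),q(\cdot|c)$ also has production $\mu_k$, so
\[
\delta\|\mu_k^+\|\ge\iint_\Omega\Big[\big(J(u)-J(c)\big)s(u|c)-(u-c)q(u|c)+\kappa s(u|c)\Big]-C\ve|\Omega| .
\]
The first two terms have a non-negative sum by Chebyshev's integral inequality, since $J'$ decreases and $s'$ increases.
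From $\iint\partial_t\psi=0$, the average of $J(u)-J(c)$ over $\Omega$ is $-\kappa+O(\ve)$.
Since $|J'|\le1$ and $s(u|c)\ge2(u-c)^2$, we get $\delta\|\mu_k^+\|\ge(\kappa^3/2-C\ve)|\Omega|$ for small $\ve$.
This contradicts $\|\mu_k^+\|\to0$.
So $g$ is a viscosity solution, and \eqref{eq:HL} is the Hopf--Lax formula.
\end{proof}

In the rest of this section, $h$ is a weak solution on $\Sigma_T$ with $\|\mu^+\|<\infty$.
Since $s$ and $q$ are bounded, $\mu$ is bounded on a sequence of cut-off functions increasing to $1$.
It is therefore a finite signed measure on the interior of $\Sigma_T$.

\begin{lem}\label{lem:trace}
Let $X(t)\in[0,1]$ be a Lipschitz curve with graph $\Gamma$.
For almost every $t$, the functions
\[
h_\tau(t',y)=\tau^{-1}\big[h(t+\tau t',X(t)+\tau y)-h(t,X(t))\big]
\]
converge locally uniformly as $\tau\to0$.
On each side of the line $y=\dot X(t)t'$ that lies in the domain, the limit has the form $J(\rho)t'-\rho y$.
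Where $0<X(t)<1$, denote the two densities by $l(t)$ and $r(t)$.
There, the time marginal of $\mu|_\Gamma$ has Lebesgue density $e(l(t),r(t))$.
\end{lem}

\begin{proof}
For almost every $t$, the functions $X$ and $h(\cdot,X(\cdot))$ have derivatives $\sigma$ and $j$ at $t$.
By the density theorem for finite measures, we may also assume that $|\mu|(B_\tau(t,X(t))\setminus\Gamma)=o(\tau)$.
Let $g$ be a limit point of $h_\tau$ on one of the half-planes.
The map $h\mapsto-h(-\,\cdot,-\,\cdot)$ preserves weak solutions and changes the sign of $\mu$.
So Lemma \ref{lem:visc} applies both to $g$ and to its image.
By \eqref{eq:HL}, $g$ is locally both semiconcave and semiconvex, hence of class $C^{1,1}$.
Its density $\rho$ is then constant along lines of speed $J'(\rho)$, and equality holds in \eqref{eq:sub} along these lines.

If $J'(\rho)\ne\sigma$, such a line meets the edge of the half-plane.
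Move the meeting point along the edge, where $g$ has slope $j$, and differentiate \eqref{eq:sub}.
This gives $J(\rho)-\sigma\rho=j$.
So the continuous function $\rho$ takes at most three values, and it is constant.
The constant solves $J(\rho)-\sigma\rho=j$, which leaves at most two possibilities for $g$.
The set of limit points is connected, so $h_\tau$ converges.

The rescaled densities $u_\tau$ and the fluxes $J(u_\tau)$ converge weakly to $\rho$ and $J(\rho)$.
As $J$ is quadratic, $u_\tau\to\rho$ in $L^2_{\mathrm{loc}}$.
The rescaled entropy productions thus converge to that of the limiting front, which proves the last claim.
\end{proof}

\begin{lem}\label{lem:char}
For each $(t_0,x_0)\in\Sigma_T$ there is a $1$-Lipschitz curve $X:[0,t_0]\to[0,1]$ with $X(t_0)=x_0$ such that, for almost every $t$, one of the following holds:
\begin{itemize}
\item[(a)] $\frac d{dt}h(t,X(t))=L(\dot X(t))$;
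\item[(b)] $0<X(t)<1$ and $l(t)>r(t)$;
\item[(c)] $X(t)=0$ and $u_-(t)<\frac12$, or $X(t)=1$ and $u_+(t)>\frac12$.
\end{itemize}
\end{lem}

\begin{proof}
Build a polygon backwards from $(t_0,x_0)$ in steps $\tau=t_0/N$.
From $(t,x)$, move to the point $(t-\tau,x-\sigma\tau)\in\Sigma_T$, $|\sigma|\le1$, that minimises
\[
D=h(t-\tau,x-\sigma\tau)+\tau L(\sigma)-h(t,x).
\]
By \eqref{eq:sub} and the choice $\sigma=0$, we have $0\le D\le\tau/4$.
If $2\tau\le x\le1-2\tau$, then Lemma \ref{lem:visc}, scaling and compactness give, for each $\ve>0$,
\[
D\le\ve\tau+C_\ve\,\mu^+\big((t-\tau,t)\times(x-2\tau,x+2\tau)\big).
\]
Suppose instead that $x<2\tau$, and that the step contains a fixed time $t'$ at which Proposition \ref{prop:trace} holds with $u_-(t')\ge\frac12$.
Then $\sigma=J'(u_-(t'))\le0$ is allowed, and it gives $D=o(\tau)$.
The right end is symmetric.

Let $X$ be a limit of the polygons as $N\to\infty$, and put $f=L(\dot X)-\frac d{dt}h(t,X)\ge0$.
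Let $E$ be the set of times at which (c) holds.
For a closed interval $A$, let $\Gamma_A$ be the graph of $X$ over $A$.
Convexity of $L$ and Fatou's lemma give
\[
\int_Af\,dt\le\ve|A|+C_\ve\,\mu^+(\Gamma_A)+\tfrac14|A\cap E| .
\]
Differentiate with respect to $A$, use Lemma \ref{lem:trace}, and let $\ve\to0$.
It follows that $f=0$ at almost every time at which neither (b) nor (c) holds.
\end{proof}

\section{The upper bound}\label{sec:upper}

\begin{prop}\label{prop:upper}
For $h\in\cK$,
\[
\mathcal J(h):=-\lim_{\ve\to0}\limsup_{n\to\infty}\frac1n\log\bP_n\{\|h^n-h\|<\ve\}\ge I(h).
\]
\end{prop}

\begin{proof}
A \emph{window} consists of a time step $[t,t+\tau]$, an interval $[a,b]$, which may be a point, and a process on a padded interval.
We say that it \emph{costs} $k$ if this process, started near $h(t,\cdot)$, ends near $h(t+\tau,\cdot)$ on $[a,b]$ with probability at most $e^{-n(k-o(1))}$.
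By Lemma \ref{lem:window}, a window costs $\Phi$.
By Lemma \ref{lem:comp}, we may first change the initial profile by $\ve$, if we also let the final profile vary by $\ve$.

Take finitely many windows whose time steps belong to one partition.
Suppose that windows with the same time step have disjoint padded intervals.
Lemma \ref{lem:local}, independence of the clocks and the Markov property give
\begin{equation}\label{eq:sum}
\mathcal J(h)\ge\sum_{\text{windows}}\min\{k,\ell(d,\tau)\}.
\end{equation}

\emph{Step 1: the equation.}
Suppose that $h$ is not a weak solution.
Then, for some $\kappa>0$, there is a set of positive measure on which $h$ is uniformly differentiable and $|\partial_th-J(u)|\ge\kappa$.
Fix $K$ with $\ell(K\tau,\tau)\ge\tau$.
For small $\tau$, at least $c\tau^{-2}$ cells of a grid of mesh $\tau\times3K\tau$ meet this set.
In each of them place a window with $a=b$ and $d=K\tau$.

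Replace the initial profile of the window by an affine one of density $\rho\in[\kappa',1-\kappa']$, where $\kappa'\ll\kappa/K$.
For small $\tau$ this can be done so that every relevant increment satisfies $|\Delta(a)-J(\rho)\tau|\ge\kappa\tau/2$, with a fixed sign.
Taking $v=\rho$ in \eqref{eq:Phi}, we find
\[
\Phi=(w-\rho)\big[\Delta(a)/J(\rho)-\tau\big]+O\big(\tau(w-\rho)^2\big).
\]
For a suitable $w$ this is at least $c'\tau$, with $c'>0$ independent of $\tau$.
Letting $\tau\to0$ in \eqref{eq:sum} gives $\mathcal J(h)=\infty$.

\emph{Step 2: the bulk term.}
Let $h$ be a weak solution, and fix $\vf\in C_c^\infty$ with $0\le\vf\le1$.
For a rectangle $Q=[t,t']\times[a,b]$, put
\[
\Pi(Q)=\int_a^b\big[s(u(t',x))-s(u(t,x))\big]dx+\int_t^{t'}\big[q(u(\cdot,b))-q(u(\cdot,a))\big].
\]
Take a square grid of mesh $\xi$ with a uniformly random origin.
The mean of $\sum_Q\vf(\text{centre of }Q)\Pi(Q)$ tends to $\langle\mu,\vf\rangle$ as $\xi\to0$.
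Refine the time grid to points $t_k$ of spacing $\tau=\xi/N$.
With $x$ running over the vertical grid lines and $u$ extended by zero, consider
\begin{equation}\label{eq:err}
\begin{aligned}
\sum_{x,k}\bigg[&\int_{-K\tau}^{K\tau}|u(t_k,x+y)-u(t_k,x)|\,dy\\
&+\int_0^\tau|u(t_k+t,x)-u(t_k,x)|\,dt\bigg].
\end{aligned}
\end{equation}
Its mean tends to $0$ as $N\to\infty$, by continuity of translations in $L^1$.
We can therefore fix $\xi$ and an origin with three properties.
First, the sum of $\Pi(Q)_+$ over the cells meeting the support of $\vf$ is at least $\langle\mu,\vf\rangle$, up to an arbitrarily small error.
Second, $\partial_th=J(u)$ almost everywhere on each vertical line.
Third, \eqref{eq:err} tends to $0$ along a subsequence of $N$, for every $K$.

Keep those cells that have $\Pi(Q)>0$, merge horizontally adjacent ones, and cut them into slices $S$ of duration $\tau$.
Fix $\ve\ll\xi$, and $K$ with $c_0\log(c_0K)\ge1/\ve$.
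Each slice with $\Pi(S)>0$ becomes a window with padding
\[
d=\max\{K\tau,\ve\Pi(S)\}.
\]
For small $\tau$ the padded intervals are disjoint, and $\ell(d,\tau)\ge\Pi(S)$.

If $d>K\tau$, take $v=w=\frac12$.
Then $\Phi\ge\Pi(S)-C(\tau+d)\ge(1-C\ve)\Pi(S)$.
If $d=K\tau$, let $v$ and $w$ be the points of $[\delta,1-\delta]$ nearest to $u(t_k,a)$ and $u(t_k,b)$.
Note that
\[
s'(v)\Delta(a)-v\tau=\int_{t_k}^{t_k+\tau}\big[s'(v)J(u(t,a))-v\big]dt,\qquad s'(v)J(v)-v=q(v).
\]
By \eqref{eq:err}, the sum of $|\Phi-\Pi(S)|$ over these windows tends to $0$ as $N\to\infty$ and then $\delta\to0$.
Since $\Pi$ is additive, \eqref{eq:sum} gives $\mathcal J(h)\ge\langle\mu,\vf\rangle$.
Hence $\mathcal J(h)\ge\|\mu^+\|$.

\emph{Step 3: the boundary term.}
We may now assume that $\|\mu^+\|<\infty$.
To the windows of Step 2 we add windows with $a=b=0$ and $d=K\tau$, where $K$ is so large that $\ell(K\tau,\tau)\ge\tau\sup\fb(\cdot|v_-)$.
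Consider a step on which $h$ is within $\ve'\tau$ of an affine solution of density $\rho$, for $x\le K\tau$.
We claim that its window costs $\tau[\fb(\rho|v_-)-o(1)]$ as $\ve'\to0$, uniformly in $\rho$.

If $v_-<\rho<1-v_-$, take $w=\rho\wedge(1-\rho)$ and raise the initial profile to an affine one of density $w$.
By Lemma \ref{lem:comp}, the new process must have $\Delta(0)\ge(J(\rho)-C\ve')\tau$.
For such increments,
\[
\Phi=[s'(w)-s'(v_-)]\Delta(0)-(w-v_-)\tau\ge\tau\big[q(w|v_-)-C\ve'\big].
\]
If $\rho<v_-\wedge\frac12$, we may assume $\rho\ge\ve'$, at the price of a factor $CK$ in the approximation error.
Take $w=\rho$, make the initial profile affine, and lower the left reservoir to the density $v=v_-\wedge(1-\rho)$.
The new process must have $\Delta(0)\le(J(\rho)+CK\ve')\tau$.
Since $w<v$, this gives $\Phi\ge\tau[q(\rho|v)-CK\ve'|\log\ve'|]$.
By \eqref{eq:b}, the claim follows.

Let $\tau\to0$.
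By Proposition \ref{prop:trace}, outside a set of times $t$ of vanishing measure, the step containing $t$ has the required property with $\rho=u_-(t)$.
The new windows therefore add $\int_0^T\fb(u_-|v_-)\,dt-o(1)$ to \eqref{eq:sum}.
The right end is treated in the same way.
\end{proof}

The upper bound already determines the typical evolution.
Put $c_-=J(v_-\wedge\frac12)$ and $c_+=J(v_+\vee\frac12)$.

\begin{prop}\label{prop:hydro}
Let $I(g)=0$ and let $h$ be a weak solution.
Suppose that $h(0,\cdot)\le g(0,\cdot)$ on $[x-t,x+t]\cap[0,1]$.
If this interval contains $0$, suppose also that $\partial_th(\cdot,0)\le c_-$; if it contains $1$, that $\partial_th(\cdot,1)\le c_+$.
Then $h(t,x)\le g(t,x)$.

Consequently, there is exactly one path of zero cost starting from $g_0$, and $h^n$ converges to it in probability.
Its density is the entropy solution with boundary data $v_\pm$.
\end{prop}

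\begin{proof}
Take the curve given by Lemma \ref{lem:char} for $g$ and the point $(t,x)$.
Case (b) does not occur.
In case (c) the trace equals $v_\pm$, so $g$ grows at rate $c_\pm$.
In case (a) we use \eqref{eq:sub}.
Thus $g-h$ is non-decreasing along the curve.

Paths of zero cost have boundary currents at most $c_\pm$, by \eqref{eq:b}, so uniqueness follows.
Convergence follows from Proposition \ref{prop:upper} and Lemma \ref{lem:tight}.
Finally, the entropy solution has $\mu\le0$, and its strong traces lie in the zero sets of the boundary costs \cite{Otto96,Vass01}.
\end{proof}

\section{The lower bound}\label{sec:lower}

\begin{prop}\label{prop:lower}
If $h(0,\cdot)=g_0$, then for every $\ve>0$,
\[
\liminf_{n\to\infty}\frac1n\log\bP_n\{\|h^n-h\|<\ve\}\ge-I(h).
\]
\end{prop}

We begin with solutions that become typical when time is reversed.

\begin{lem}\label{lem:follow}
Let $g$ be a weak solution on $[0,\tau]\times[a,b]$ with $\mu\ge0$.
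Suppose that its right trace is $w$, and that its left trace is either $v$ or a constant in $[0,(1-v)\wedge\frac12]$.
Run the process on $[a,b]$ with reservoir densities $v,w$, from heights converging to $g(0,\cdot)$.
It stays within any given distance of $g$ with probability at least $e^{-n\Phi-o(n)}$, where $\Phi$ is given by \eqref{eq:Phi} with $d=0$.
\end{lem}

\begin{proof}
The density $1-u(\tau-t,x)$ has non-positive entropy production.
Its traces have zero cost for the reservoir densities $1-v$ and $1-w$.
Apply Proposition \ref{prop:hydro} to the holes of the reversed process.
Together with Lemma \ref{lem:comp}, it shows that the reversed process, started near $g(\tau,\cdot)$, follows $g$ backwards with probability tending to one.
Now sum \eqref{eq:rev} over these trajectories, and count the initial and final configurations as in Lemma \ref{lem:window}.
This gives the bound for some initial configuration near $g(0,\cdot)$.
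Lemma \ref{lem:comp} gives it for all of them.
\end{proof}

Fix $K\ge2$ such that $\ell(K\tau,\tau)/\tau$ exceeds by $2$ all values of $e$, $\fb(\cdot|v_-)$ and $\fb(\cdot|1-v_+)$.
A \emph{control} at $x$ of \emph{price} $k$ is a sequence of events of probability at least $e^{-n\tau k-o(n)}$.
The events may depend only on the clocks within distance $K\tau$ of $x$ during $[0,\tau]$, and on independent auxiliary clocks.
A control \emph{enforces} a property if, conditionally on it, the property has probability tending to one, uniformly in the initial heights.

\begin{lem}\label{lem:control}
Let $\ve\in(0,1)$ and let $\tau$ be small.
\begin{itemize}
\item[(i)] For $l>r$ and $K\tau<x<1-K\tau$, a control at $x$ of price $e(l,r)+\ve$ enforces
\[
h^n\big(\tau,x+(1-l-r)\tau\big)\le h^n(0,x)+(lr+\ve)\tau .
\]
\item[(ii)] For $\rho<\frac12$, a control at $0$ of price $\fb(\rho|v_-)+\ve$ enforces
\[
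h^n(\tau,0)\le h^n(0,0)+(J(\rho)+\ve)\tau .
\]
\item[(iii)] For any $\rho$, a control at $0$ of price $\fb(\rho|v_-)+\ve$ enforces
\[
\min_{y\le3K\tau}\big[h^n(\tau,y)+\rho y\big]\ge\min_{y\le4K\tau}\big[h^n(0,y)+\rho y\big]+(J(\rho)-\ve)\tau .
\]
\end{itemize}
\end{lem}

\begin{proof}
Below, $\delta>0$ is small in terms of $\ve$ and $K$.
Each event defined by a process on a subinterval is intersected with the event that locality holds across its padding.
By the choice of $K$, this does not change its price.

(i) By continuity we may assume that $\delta\le r<l\le1-\delta$.
On $[x-K\tau,x+K\tau]$ take $v=1-\delta$ and $w=\delta$.
Consider the self-similar solution centred at $x$ that consists of a rarefaction from $v$ to $l$, the antishock $(l,r)$, and a rarefaction from $r$ to $w$.
For this solution $\Phi=\tau e(l,r)$.
The control is the event of Lemma \ref{lem:follow}.
Every profile with the same value at $x$ lies below the initial profile of this solution, up to $K\delta\tau$.
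Lemmas \ref{lem:comp} and \ref{lem:local} now give the claim.

(ii) Suppose first that $\rho\le1-v_-$; we may assume $\rho\ge\delta$.
On $[0,K\tau]$ take $w=\delta$ and initial density $\delta$.
Consider the solution that equals $\rho$ near $0$ and is joined to $\delta$ by a rarefaction.
Then $\Phi=\tau q(\rho|v_-)=\tau\fb(\rho|v_-)$, and we conclude as in (i).

If $1-v_-<\rho<\frac12$, then $\fb(\rho|v_-)=e(1-\rho,\rho)$.
Divide $[0,\tau]$ into many short steps.
In each of them apply (i) at $x=\ve\tau/4$, with $(l,r)=(1-\rho,\rho)$ and error $\ve/2$.
The heights at $0$ and $x$ differ by at most $x$, so the claim follows.

(iii) We construct a control that enforces the claim for the affine initial profile $-\rho y$.
Locality across $[3K\tau,4K\tau]$ and Lemma \ref{lem:comp} then give the general case.
If $J(\rho)\le c_-$, no conditioning is needed, by Proposition \ref{prop:hydro}.
Otherwise $v_-<\rho<1-v_-$.

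Suppose that $\rho\le\frac12$.
On $[0,K\tau]$ take $w=\rho$, and let the control be the event $\Delta(0)\ge(J(\rho)-\delta)\tau$.
By Lemma \ref{lem:follow} for the constant solution, its price is $q(\rho|v_-)$.
On this event the original process has the same increment at $0$.
We must check that the conditioning creates no other deviation.
Apply Lemmas \ref{lem:local} and \ref{lem:window} with $[a,b]=[0,3K\tau]$, $d=K\tau$ and $w=\rho$.
Since $\int_a^b(u_1-\rho)=\Delta(0)-\Delta(b)$,
\[
\Phi=\tau q(\rho|v_-)+[s'(\rho)-s'(v_-)]\big[\Delta(0)-J(\rho)\tau\big]+\int_0^{3K\tau}s(u_1|\rho)\,dx .
\]
So, conditionally on the control, the final profile concentrates near the set where the last integral is at most $C\delta\tau$.
Such profiles are within $C\sqrt{K\delta}\,\tau$ of an affine one of density $\rho$, which proves the claim.

Suppose finally that $\rho>\frac12$, and put $\rho'=1-\rho$.
Then $\fb(\rho'|v_-)=\fb(\rho|v_-)$.
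The function
\[
J(\rho)t+\min\{-\rho'y-\ve\tau/2,\,-\rho y\}
\]
is a weak solution.
It starts below $-\rho y$ and has density $\rho'$ for $y\le\ve\tau/2$.
Divide $[0,\tau]$ into steps of length $\tau'<\ve\tau/(8K)$.
In each of them use the control just built, for $\rho'$ and with error $\ve/2$.
For $y\le3K\tau'$, the process loses at most $\ve\tau'/2$ per step against this solution.
For larger $y$, away from the right end, it loses nothing, by locality and Proposition \ref{prop:hydro}.
Summing over the steps proves the claim.
\end{proof}

Controls (i) and (ii) give only upper bounds on the height.
To avoid pushing it too low, we use them only when the process lies above its target.

\begin{proof}[Proof of Proposition \ref{prop:lower}]
Let $I(h)<\infty$.
Choose $m$ points, $\ve$-dense in $\Sigma_T$, whose times are dyadic multiples of $T$.
From them draw the curves $X_1,\dots,X_m$ of Lemma \ref{lem:char}.
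When a curve, followed backwards, first meets an earlier one, let it continue along that one.
Let $k(t)$ be the sum of the two boundary costs at time $t$ and of $e(l(t),r(t))_+$ over the distinct interior points of the curves.
By Lemma \ref{lem:trace},
\[
\int_0^Tk(t)\,dt\le I(h),\qquad k\le Cm .
\]

Divide $[0,T]$ into dyadic steps of length $\tau$.
Call a time $t'$ \emph{good} if the conclusions of Proposition \ref{prop:trace} and Lemmas \ref{lem:trace} and \ref{lem:char} hold at $t'$, and if on the step containing $t'$:
\begin{itemize}
\item the functions $X_j$ and $h(\cdot,X_j(\cdot))$ are within $\ve\tau$ of their linearisations at $t'$, and so is $h$ within distance $4K\tau$ of each end;
\item no curves merge or end, and the distinct points among $0$, $1$ and the $X_j(t')$ are at least $20K\tau$ apart.
\end{itemize}
For small $\tau$, the other times have measure at most $\ve/m$.
Call a step good if it contains a set of good times of positive measure.
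In each good step select a good $t'$ at which $k$ is at most its average over that set.
Then $\sum\tau k(t')\le I(h)+C\ve$.

At the start $t$ of a good step, we choose controls from Lemma \ref{lem:control}, with error $\ve/m$, by the following rules.
\begin{itemize}
\item On a curve of type (b) at $t'$, use (i) if $h^n\ge h$ at $(t,X_j(t))$.
\item If $h^n(t,0)<h(t,0)$, use (iii) with $\rho=u_-(t')$.
\item If $h^n(t,0)\ge h(t,0)$ and $u_-(t')<\frac12$, use (ii) with $\rho=u_-(t')$.
\end{itemize}
The same rules apply at the right end, and the other steps are not controlled.
The controls of one step are independent, and their total price is at most $k(t')+C\ve$.
They are separated by regions of unconditioned clocks.
By locality, each still enforces its conclusion when we condition on all of them.

Let $E^-(t)=\max_x(h-h^n)(t,x)$.
Let $E^+(t)$ be the maximum of $(h^n-h)_+(t,X_j(t))$ over the curves defined at time $t$.
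We claim that in a good step, with conditional probability tending to one,
\begin{equation}\label{eq:step}
E^\pm(t+\tau)\le\max\{E^\pm(t),CK\tau\}+C\ve\tau .
\end{equation}
The estimates used below are uniform in the configuration at time $t$, because profiles modulo constants form a compact set.

Consider $E^-$ first.
Within distance $3K\tau$ of a point where $h^n\ge h$ at time $t$, Lemma \ref{lem:tight} gives the bound $CK\tau$.
This covers the neighbourhoods of the controls (i), and of each end at which (iii) is not used.
Near an end at which (iii) is used, that control gives the bound $E^-(t)+C\ve\tau$.
At all remaining points, the process agrees with an unconditioned one, by locality.
There we apply Proposition \ref{prop:hydro} to the weak solution $h-E^-(t)$.

Now consider $E^+$.
By Proposition \ref{prop:upper}, it is negligible that $h^n$ violates \eqref{eq:sub} by $\ve\tau$.
So along a curve of type (a), $h^n-h$ increases by at most $C\ve\tau$.
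Along a curve of type (b) or (c), the same holds if control (i) or (ii) is used.
If it is not used, then $h^n-h\le C\ve\tau$ on the curve at time $t$, and so $h^n-h\le C\tau$ on it at time $t+\tau$.
This proves \eqref{eq:step}.

In the other steps, whose total length is at most $\ve$, the errors $E^\pm$ increase by at most $C\tau$.
By the Markov property, with probability at least $\exp\{-n[I(h)+C\ve]-o(n)\}$ we have $E^\pm\le C(K\tau+\ve)$ at all grid times.
Here $C$ depends on $T$ but not on $m$ or $\ve$.
The upper estimate holds in particular at the $m$ chosen points.
By Lemma \ref{lem:tight}, $\|h^n-h\|\le C(K\tau+\ve)$ outside a negligible event.
Since $\ve$ and $\tau$ are arbitrarily small, the proof is complete.
\end{proof}

\section{Stationary state and current}\label{sec:stat}

Theorem \ref{thm:dyn} and Lemma \ref{lem:comp} have the following consequence.
For any path $h$ of finite cost and any profile $g$, there is a path $h'$ with
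\begin{equation}\label{eq:shadow}
h'(0,\cdot)=g,\qquad I(h')\le I(h),\qquad\|h'-h\|\le\|g-h(0,\cdot)\| .
\end{equation}
Let $I_T(u,u')$ be the least cost of a path from density $u$ to density $u'$ in time $T$.
It is jointly lower semicontinuous, by \eqref{eq:shadow}.
By the Markov property, $I_{T+T'}(u,u'')\le I_T(u,u')+I_{T'}(u',u'')$.

\begin{proof}[Proof of Theorem \ref{thm:stat}]
We use the Freidlin--Wentzell scheme, cf.\ \cite{BG04}.
Outside the coexistence line $v_-=1-v_+<\frac12$, every entropy solution converges as $t\to\infty$ to the same constant \cite[Section 2.2]{Baha12}.
Let $\cE$ consist of this constant.
On the coexistence line, let $\cE=\{F_y:y\in[0,1]\}$.

We first show that $\cE$ meets every non-empty closed set of densities that is invariant under the time-one entropy flow.
Only the coexistence line needs an argument.
Comparison with the boundary data $(v_-,v_-)$ and $(v_+,v_+)$ shows that the set contains a density with values in $[v_-,v_+]$.
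The solution starting from it satisfies $\partial_th\ge J(v_-)$ everywhere and $\partial_th(\cdot,0)\le J(v_-)$.
So $h-J(v_-)t$ increases to a limit.
The limit is a stationary entropy solution with values in $\{v_-,v_+\}$, and hence is some $F_y$.

The space of densities is compact.
Every subsequence of $(\pi_n)$ therefore has a further subsequence that satisfies a large deviation principle, with some rate function $V$.
Theorem \ref{thm:dyn} holds for all convergent sequences of initial data, so stationarity gives
\begin{equation}\label{eq:fix}
V(u')=\min_u\big[V(u)+I_T(u,u')\big],\qquad T>0 .
\end{equation}
Let $W$ be the lower semicontinuous envelope of $u\mapsto\inf\{I_T(\bar u,u):T>0,\ \bar u\in\cE\}$.
We prove that $V=W$.

The zero set of $V$ is non-empty, closed and invariant, so it meets $\cE$.
On the coexistence line it contains all of $\cE$.
To see this, start from $F_y$ with $0<y<1$, and run the entropy solution with left datum $v_-\pm\delta$.
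Until the shock reaches an end, this solution stays within $O(\delta)$ of $\cE$ and costs $O(\delta^2)$ per unit time.
Its shock moves at a speed of order $\delta$, in a direction determined by the sign.
So it comes within $O(\delta)$ of any $F_{y'}$ at cost $O(\delta)$.
Now use \eqref{eq:shadow}, \eqref{eq:fix} and lower semicontinuity.
Thus $V=0$ on $\cE$ in all cases, and \eqref{eq:fix} gives $V\le W$.

Conversely, let $V(u_0)<\infty$.
Iterating \eqref{eq:fix} yields densities $u_1,u_2,\d, \dots$ with
\[
\sum_{k\ge0}I_1(u_{k+1},u_k)\le V(u_0).
\]
The terms tend to zero.
By Proposition \ref{prop:hydro}, the set of limit points of $(u_k)$ is invariant under the time-one entropy flow, so it meets $\cE$.
Since $I_k(u_k,u_0)\le V(u_0)$, \eqref{eq:shadow} gives $W(u_0)\le V(u_0)$.

The whole sequence $\pi_n$ therefore satisfies the large deviation principle with rate function $W$.
By \eqref{eq:I}, $W$ depends only on $v_-$ and $v_+$.
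TASEP with entry rate $v_-$ and exit rate $1-v_+$ belongs to our class, and its stationary rate function is $\mathcal F$ \cite{DLS03,BZ24}.
Hence $W=\mathcal F$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:current}]
Weak solutions have currents in $[0,\frac14]$, so let $j$ lie in this interval.
By symmetry, assume that $v_*=v_-$.
The constant solution $\rho\le\frac12$ with $J(\rho)=j$ costs $TG(j)$, by \eqref{eq:b}.
Changing its initial profile to $g_0$ through \eqref{eq:shadow} changes its total current by $O(1)$.
This gives the lower bound on the probability.

For the upper bound, let $h$ have finite cost and mean current within $\ve$ of $j$.
Suppose that $j\ge J(v_*\wedge\frac12)$, so that the first term of \eqref{eq:G} vanishes.
We have
\[
\fb(\rho|v)\ge\int_{v\wedge\frac12}^{\frac12}\Big(\frac{J(\rho)}{J(c)}-1\Big)_+dc,
\]
and the right side is convex in $J(\rho)$.
The total currents at the two ends differ by at most $1$.
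Jensen's inequality gives $I(h)\ge TG(j)-C(\ve T+1)$.

Suppose instead that $j<J(v_*\wedge\frac12)$, so that only the first term of \eqref{eq:G} remains.
Take the curve of Lemma \ref{lem:char} ending at $(T,0)$, and put $f=\frac d{dt}h(t,X(t))$.
For a closed interval $B\subset(0,v_*)$, consider
\[
\int_B\Big(1-\frac{f+c\dot X}{J(c)}\Big)dc .
\]
In case (a) this is non-positive.
In case (b) we have $J(c)-f-c\dot X=(l-c)(c-r)$, so it is at most $e(l,r)$.
In case (c) we have $\dot X=0$ almost everywhere, and it is at most the boundary cost, by \eqref{eq:b}.
Integrating in time,
\[
I(h)\ge T\int_B\Big(1-\frac j{J(c)}\Big)dc-C_B(\ve T+1).
\]
The supremum of the integral over $B$ is $G(j)$, and Theorem \ref{thm:dyn} completes the proof.
\end{proof}

\end{document}
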